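# Regularity and pinching theorems for the cross curvature flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove higher derivative estimates for the cross curvature flow of Chow and Hamilton, with no symmetry, embeddability or smallness assumption. It follows that the flow continues as long as its scalar curvature is bounded. We then show that every strictly pointwise ½-pinched metric of positive curvature flows to a round metric. In negative curvature we reduce the Chow–Hamilton conjecture to a bound on the pinching ratio, and we prove it under an integral pinching condition whose constant does not depend on the manifold.

## 1. Introduction

Let $(M,g)$ be a closed connected three-manifold whose sectional curvature has a strict sign $\varepsilon=\pm1$. Put
$$P=\varepsilon\left(\tfrac12Rg-\mathrm{Ric}\right),\qquad V=P^{-1},\qquad h=(\det P)\,V,$$
where symmetric tensors are identified with endomorphisms. The plane orthogonal to a unit vector $e$ has curvature $\varepsilon P(e,e)$, so $P>0$. The *cross curvature flow* [CH] is the fully nonlinear system
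$$\partial_tg=-2\varepsilon h. \tag{1.1}$$
A solution is understood to be smooth with $P>0$, and $[0,T)$ is its maximal interval. We say that it *converges* if $\mathrm{Vol}(g(t))^{-2/3}g(t)$ tends in $C^\infty$, as $t\to T$, to a metric of constant curvature of sign $\varepsilon$.

Chow and Hamilton conjectured that for $\varepsilon=-1$ the solution exists for all time and converges. At the end of their paper, citing Andrews, they single out the problem of "local in time regularity (higher derivative estimates)".

### Previous results

- Short-time existence was proved in [CH, Bu]. The paper [CH] also contains two monotonicity formulas, and shows that $P$ cannot degenerate in finite time while the curvature is bounded.
- Knopf and Young [KY] proved convergence for data in a $C^{2,\alpha}$ neighbourhood of a given hyperbolic metric. The neighbourhood depends on that metric.
- If the universal cover embeds as a hypersurface in Minkowski or Euclidean four-space, (1.1) reduces to the Gauss curvature flow, which is a scalar equation. Convergence then follows from [ACFM] and [BCD] respectively. See also [BIS].
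- DeBlois, Knopf and Young [DKY] proved derivative estimates and long-time existence for rotationally symmetric metrics on a solid torus. They proposed using the flow to deform the metrics of the Gromov–Thurston $2\pi$-theorem to hyperbolic metrics.
- Locally homogeneous solutions are studied in [CNS].

The preprint [Li] claims the full conjecture, but its main computation replaces the indefinite expression $\sum\nabla_lP_{ik}\nabla_kP_{il}$ by $|\nabla\operatorname{tr}P|^2$. The statement is still cited as a conjecture in [HT]. Unpublished estimates of Andrews are mentioned in [CH]; I have not seen them.

### New results

The first theorem settles the regularity problem. It is the analogue of Shi's estimates and Hamilton's continuation criterion for the Ricci flow.

**Theorem 1.** *Let $\varepsilon=\pm1$.*

*(a) If $\Lambda^{-1}\le P\le\Lambda$ on $M\times[0,t_0]$, then $|\nabla^kP|\le C(k,\Lambda)(1+t^{-k/2})$ for all $k\ge1$ and $0<t\le t_0$.*

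*(b) If $T<\infty$, the scalar curvature is unbounded on $M\times[0,T)$.*

**Theorem 2.** *Let $\varepsilon=1$, and suppose that $\operatorname{tr}P\cdot\operatorname{tr}P^{-1}<10$ everywhere at $t=0$. Then $T<\infty$, the diameter tends to zero, and the flow converges. In particular this holds if, at each point, the largest sectional curvature is less than twice the smallest.*

For the negative case, write
$$\Theta(g)=\frac{\max_M\lambda_{\max}(P)}{\min_M\lambda_{\min}(P)},\qquad v(g)=\min_{x\in M}\mathrm{Vol}\,B(x,1).$$

**Theorem 3.** *Let $\varepsilon=-1$.*

*(a) The flow exists for all time and converges if and only if $\sup_{t<T}\Theta(g(t))<\infty$.*

*(b) For each $\Theta_0<3$ there is $\delta_0>0$, independent of $M$, such that the flow exists for all time and converges whenever the initial metric satisfies*
$$\Theta(g_0)\le\Theta_0,\qquad\int_M|P-I|^2\,dv\le\delta_0\,v(g_0).$$

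Part (b) achieves the goal of [DKY] for all sufficiently long Dehn fillings of a given manifold.

**Corollary 4.** *Let $N$ be an orientable one-cusped hyperbolic three-manifold of finite volume. For all but finitely many slopes, the flow deforms the $2\pi$-metric (7.3) on the Dehn filling to a hyperbolic metric through negatively curved metrics.*

**The full Chow–Hamilton conjecture is not proved here.** By Theorem 3(a), what remains is exactly a bound on $\Theta$.

### Method

The flow (1.1) is homogeneous of degree two in the curvature. Like the porous medium equation, it degenerates where the curvature is relatively small.

Andrews and McCoy [AM] overcame this difficulty for hypersurfaces. Pinching that improves at high curvature forces global roundness through integral inequalities, before any regularity is known. Roundness then gives a lower bound for the speed, and a perturbation argument of Cordes–Nirenberg type replaces concavity in the regularity theory.

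We carry this scheme over to an intrinsic system. The almost-Schur lemma replaces their inequalities for mixed volumes, and a De Giorgi lemma replaces their spherical barriers. A Liouville theorem allows the perturbative step to work for every pinching constant.

## 2. Evolution equations

Write $\sigma=\operatorname{tr}P$, $H=\operatorname{tr}h$, $K=\sqrt{\det P}$ and $\mathring P=P-\frac13\sigma I$. Averages are denoted by $\operatorname{avg}$. We have $\partial_t\,dv=-\varepsilon H\,dv$. The rescaling $g\mapsto\rho g$, $t\mapsto\rho^2t$ preserves (1.1) and divides $P$ by $\rho$.

The Bianchi identity says that $\operatorname{div}P=0$. Hence $\Box=P^{kl}\nabla_k\nabla_l$ equals $\operatorname{div}(P\nabla\,\cdot)$. Let $D_t$ be the time derivative in evolving orthonormal frames, and put $L=D_t-\Box$ and $|\nabla f|_P^2=P(\nabla f,\nabla f)$.

Chow and Hamilton [CH, §3] computed
$$\partial_tP^{ij}=\nabla_k\nabla_l(P^{kl}P^{ij}-P^{ik}P^{jl})+\varepsilon\left(\det P\,g^{ij}+HP^{ij}\right).$$
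They state this for $\varepsilon=-1$. The other case follows by reversing the signs of $t$ and $P$.

In an eigenframe of $P$, with eigenvalues $\lambda_i$, the tensor $P^{jl}[\nabla_k,\nabla_l]P^{ik}$ is diagonal. Its first entry is
$$\varepsilon\lambda_1\big(\lambda_3(\lambda_1-\lambda_2)+\lambda_2(\lambda_1-\lambda_3)\big)=\varepsilon(H\lambda_1-3\det P).$$
Also $D_tP^{ij}=\partial_tP^{ij}-2\varepsilon\det P\,g^{ij}$. Therefore
$$LP_{ij}=-\nabla_lP_{ik}\nabla_kP_{jl}+2\varepsilon\det P\,\delta_{ij}. \tag{2.1}$$

In an eigenframe put
$$X_{kij}=\sqrt{\frac{\lambda_k}{\lambda_i\lambda_j}}\,\nabla_kP_{ij},\qquad N_i=\sum_{k,l}X_{kil}X_{lik},\qquad S_i=\sum_{k,l}X_{kil}^2 .$$
Then $X_{kij}=X_{kji}$, $\sum_iX_{iik}=0$ and $|N_i|\le S_i$. The chain rule applied to (2.1) gives
$$L\sigma=-\sum_i\lambda_iN_i+6\varepsilon\det P, \tag{2.2}$$
$$(LV)(\xi,\xi)=\sum_{k,l}(Y_{kl}Y_{lk}-2Y_{kl}^2)-2\varepsilon\det P\,|V\xi|^2,\qquad Y_{kl}=\sum_i\frac{\xi_iX_{kil}}{\sqrt{\lambda_i}}, \tag{2.3}$$
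$$L\log\det P=\sum_i(S_i-N_i)+2\varepsilon H. \tag{2.4}$$
Moreover,
$$\sum_i(S_i-N_i)=\tfrac12\sum_{i,k,l}(X_{kil}-X_{lik})^2\ge\sum_k\sum_{i\ne k}(X_{kii}-X_{iik})^2\ge\tfrac12|\nabla\log\det P|_P^2 .$$
As in [CH], it follows that
$$LK\ge\varepsilon HK,\qquad\frac d{dt}\int_MK\,dv\ge0. \tag{2.5}$$

**Lemma 5.** *Let $e$ be a unit eigenvector of $P$ at a point $x$.*

*(i) If its eigenvalue is $\min_M\lambda_{\min}$, then $(D_tP)(e,e)\ge2\varepsilon\det P$.*

*(ii) If its eigenvalue is $\max_M\lambda_{\max}$, and $\lambda_{\max}\le3\lambda_{\min}$ at $x$, then $(D_tP)(e,e)\le2\varepsilon\det P$.*

*Proof.* Take $e=e_1$ and put $W_{kl}=\nabla_kP_{1l}$. By (2.1), we must compare $(\Box P)_{11}$ with $\sum W_{kl}W_{lk}$. Extend $e$ so that $\nabla_ke=\sum_l\Gamma_{kl}e_l$ at $x$. The function $f=(P-\lambda_1(x)g)(e,e)$ has a minimum at $x$ in case (i) and a maximum in case (ii). At $x$,
$$\Box f=(\Box P)_{11}+\sum_{k,l}\lambda_k\big(4W_{kl}\Gamma_{kl}+2(\lambda_l-\lambda_1)\Gamma_{kl}^2\big).$$
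In case (i), take $\Gamma_{kl}=-W_{kl}/\lambda_l$. This gives
$$(\Box P)_{11}\ge2\sum\frac{\lambda_k}{\lambda_l}W_{kl}^2\ge\sum W_{kl}W_{lk}.$$
In case (ii), take $\Gamma_{kl}=W_{kl}/(2\lambda_k)$ and use $\lambda_1-\lambda_l\le2\lambda_k$. This gives
$$(\Box P)_{11}\le-\sum W_{kl}^2\le\sum W_{kl}W_{lk}.\qquad∎$$

In particular, if $P\le\Lambda$ on $[0,t]$, then
$$\min_M\lambda_{\min}(t)\ge e^{-2\Lambda^2t}\min_M\lambda_{\min}(0). \tag{2.6}$$

## 3. Proof of Theorem 1

**Proposition 6 (Liouville theorem).** *Let $P$ be a smooth field of symmetric matrices on $\mathbb R^3\times(-\infty,0]$ such that*
$$\Lambda^{-1}\le P\le\Lambda,\qquad\partial_iP_{ij}=0,\qquad LP_{ij}=-\partial_lP_{ik}\,\partial_kP_{jl}.$$
*Then $P$ is constant.*

Step 1 below uses convex functions and the weak Harnack inequality, as in the theory of diagonal systems [Ca]. Step 3 is the compactness method of [GG]. Step 2 depends on the special structure of the equation.

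*Proof.* Constants depend only on $\Lambda$. Let $Q_R=B_R\times(-R^2,0]$ and
$$\mathcal E(R)=\operatorname{avg}_{Q_R}\big|P-\operatorname{avg}_{Q_R}P\big|^2 .$$
Formula (2.3), without its last term, gives for every constant vector $\xi$
$$L\big(V(\xi,\xi)\big)\le-\sum_{k,l}Y_{kl}^2\le0. \tag{3.1}$$

*Step 1: $\mathcal E(R)\to0$ as $R\to\infty$.* The function $w=\sup V(\xi,\xi)-V(\xi,\xi)$ is a bounded nonnegative supersolution of a uniformly parabolic equation in divergence form, and $\inf w=0$. For $0<\kappa<1$, the weak Harnack inequality [Tr] gives
$$\operatorname{avg}_{B_R\times(-R^2,-\kappa R^2)}w\le C(\kappa)\inf_{B_R\times(-\kappa R^2/2,\,0]}w.$$
The right side tends to zero as $R\to\infty$. Hence $\limsup_{R\to\infty}\operatorname{avg}_{Q_R}w\le\kappa\sup w$ for every $\kappa$, so these averages tend to zero. By polarization, there is a constant matrix $V_\infty$ with $\operatorname{avg}_{Q_R}|V-V_\infty|\to0$. The claim follows from the bounds on $P$.

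*Step 2: a Caccioppoli inequality.* Let $A$ be a constant symmetric matrix with $\Lambda^{-1}\le A\le\Lambda$, and put $E=P-A$. Since $\operatorname{div}P=0$, the equation can be written as
$$LP_{ij}=-\partial_l\big(E_{ik}\,\partial_kP_{jl}\big). \tag{3.2}$$
Set
$$\eta=\operatorname{tr}(AV)+\operatorname{tr}(A^{-1}P)-6 .$$
As a function of $P$, this is smooth, nonnegative and zero at $A$. Thus $0\le\eta\le C|E|^2$ and $|\nabla\eta|\le C|E||\nabla P|$.

Write $A=\sum_{\alpha=1}^3\xi_\alpha\otimes\xi_\alpha$. Then (3.1) gives $L\operatorname{tr}(AV)\le-c|\nabla P|^2$. Combining this with (3.2),
$$L\eta\le-c|\nabla P|^2+\operatorname{div}Z,\qquad|Z|\le C|E||\nabla P|.$$
Multiply by the square of a space-time cutoff, integrate by parts and use Young's inequality. We obtain
$$\iint_{Q_{R/2}}|\nabla P|^2\le CR^{-2}\iint_{Q_R}|P-A|^2. \tag{3.3}$$

*Step 3: decay.* We claim that there are $\vartheta\in(0,\frac14)$ and $\delta>0$ such that
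$$\mathcal E(R)\le\delta\quad\Longrightarrow\quad\mathcal E(\vartheta R)\le\tfrac12\mathcal E(R). \tag{3.4}$$
By scaling we may take $R=1$. Suppose that no $\delta$ works for a given $\vartheta$. Then there are solutions $P_j$ with $\delta_j^2:=\mathcal E_j(1)\to0$ and $\mathcal E_j(\vartheta)>\frac12\delta_j^2$.

Let $A_j=\operatorname{avg}_{Q_1}P_j$ and $u_j=(P_j-A_j)/\delta_j$. On $Q_{1/2}$, the $u_j$ are bounded in $L^2_tH^1_x$ by (3.3), and the $\partial_tu_j$ are bounded in $L^2_tH^{-1}_x$ by (3.2). By the Aubin–Lions lemma, after passing to a subsequence, $u_j\to u$ in $L^2(Q_{1/2})$ and $A_j\to A$.

Since $|P_j-A_j||\nabla u_j|\to0$ in $L^1$, equation (3.2) passes to the limit $\partial_tu=A_{kl}\partial_k\partial_lu$. Interior estimates for this equation give
$$\tfrac12\le\operatorname{avg}_{Q_\vartheta}\big|u-\operatorname{avg}_{Q_\vartheta}u\big|^2\le C\vartheta^2 .$$
This is false for small $\vartheta$, which proves (3.4).

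Finally fix $r>0$. By Step 1, $\mathcal E(\vartheta^{-j}r)\le\delta$ for large $j$. Iterating (3.4) gives $\mathcal E(r)\le2^{-j}\delta$. Hence $\mathcal E(r)=0$. ∎

*Proof of Theorem 1(a).* By translating time we may assume $t_0\le1$. For $0<r\le1$ consider $\hat g(t)=r^{-2}g(t_1+r^2t)$, and keep $P$ unchanged as an endomorphism. With respect to $\hat g$:

- $P$ is divergence free and satisfies (2.1) with the last term multiplied by $r^2$;
- the curvature of $\hat g$ is $r^2$ times a linear expression in $P$;
- $\partial_t\hat g$ is $r^2$ times a quadratic expression in $P$.

In this setting, a bound on $|\nabla P|$ over a unit time interval implies bounds on all $|\nabla^kP|$ over its second half, uniformly in $r$. This is Shi's argument [Sh]. Differentiating the equation gives
$$L\nabla^kP=\sum_{\substack{i+j=k+2\\ i,j\ge1}}\nabla^iP*\nabla^jP+r^2\sum_{i+j+l=k}\nabla^iP*\nabla^jP*\nabla^lP .$$
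Put $u_k=|\nabla^kP|^2$. If $k\ge2$ and $u_1,\dots,u_{k-1}$ are bounded, then
$$Lu_{k-1}\le-cu_k+C,\qquad Lu_k\le-cu_{k+1}+C(1+u_k)^{3/2},\qquad|\nabla u_{k-1}||\nabla u_k|\le Cu_ku_{k+1}^{1/2}.$$
For large $B$, the function $F=(B+u_{k-1})u_k$ therefore satisfies $LF\le-cF^2+C$. The maximum principle bounds $F$ after any positive time, which completes the induction.

It thus suffices to bound $G=\max\sqrt t\,|\nabla P|$ for the original flow, since the higher estimates then follow by taking $r^2=t_1/2$.

Suppose that $G\to\infty$ along a sequence of solutions, with the maxima attained at $(x_1,t_1)$. Take $r=\sqrt{t_1}/G$, so that $r\to0$. After rescaling, $|\nabla P|\le\sqrt2$ for $-G^2/2\le t\le0$, and $|\nabla P|(x_1,0)=1$. Hence all derivatives of $P$ are bounded on compact time intervals. The curvature of $\hat g$, the tensor $\partial_t\hat g$, and all their derivatives are $O(r^2)$.

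Pull back by the exponential map of $\hat g(0)$ at $x_1$, which is a local diffeomorphism on a ball of radius $c/r$. The metrics converge smoothly to the static Euclidean metric. A subsequence of the tensors $P$ converges to a solution as in Proposition 6 with $|\nabla P|(0,0)=1$. This is a contradiction. ∎

*Proof of Theorem 1(b).* If $|R|=2\sigma$ is bounded and $T<\infty$, then (2.6) gives $\Lambda^{-1}\le P\le\Lambda$ for some $\Lambda$. By (a), $g(t)$ converges smoothly as $t\to T$ to a metric with $P>0$. Short-time existence [Bu] then extends the flow past $T$, a contradiction. ∎

## 4. A convergence criterion

**Lemma 7.** *Let $s(t)$ and $\delta(t)$ be positive functions with $\delta(t)\to0$ as $t\to T$ and $\int^Ts^2\sqrt\delta\,dt<\infty$. Suppose that for $t$ near $T$ the metric $s(t)g(t)$ satisfies*
$$\operatorname{diam}\le C,\qquad|\nabla^kP|\le C_k\quad(k\ge0),\qquad|\mathring P|\le\delta(t).$$
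*Then the flow converges.*

*Proof.* For the metric $sg$, interpolation gives $|\nabla^k\mathring P|\le C_k\sqrt\delta$. The Bianchi identity reads $\nabla\sigma=-3\operatorname{div}\mathring P$. With the diameter bound, this shows that $h-\frac13(\operatorname{avg}H)I$ and all its derivatives are $O(\sqrt\delta)$.

The volume of $sg$ is bounded above, so $\tilde g=\mathrm{Vol}(g)^{-2/3}g$ is a multiple of $sg$ by a factor bounded below. Hence
$$|\tilde\nabla^k\partial_t\tilde g|_{\tilde g}\le C_ks^2\sqrt\delta .$$
These bounds are integrable in time, so $\tilde g$ converges smoothly to a metric (compare [Ha, §14]). The limit is Einstein and therefore has constant curvature. The sign is $\varepsilon$, because $\pi_1M$ is finite when $\varepsilon=1$, and is infinite with no subgroup $\mathbb Z^2$ when $\varepsilon=-1$. ∎

## 5. Positive curvature: pinching improves

In §§5–6 we take $\varepsilon=1$. Define
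$$\Phi=\log\frac{\sigma\operatorname{tr}V}9,\qquad n_i=\frac{\lambda_i}\sigma,\qquad m_i=\frac1{\lambda_i\operatorname{tr}V},\qquad\theta_i=n_i-m_i .$$
By (2.2), (2.3) and $|V|^2\ge\frac13(\operatorname{tr}V)^2$,
$$L\Phi\le-\mathcal Q-\frac{6\det P}\sigma\,(e^\Phi-1), \tag{5.1}$$
where
$$\mathcal Q=\sum_i(\theta_iN_i+2m_iS_i)-\sum_k\Big[\Big(\sum_in_iX_{kii}\Big)^2+\Big(\sum_im_iX_{kii}\Big)^2\Big].$$
Also $\sqrt{\lambda_k}\,\nabla_k\Phi=\sum_i\theta_iX_{kii}$.

**Lemma 8.** *Suppose that $\sigma\operatorname{tr}V<10$. Then $\mathcal Q>0$ for every nonzero $X$ that is symmetric in its last two indices and satisfies $\sum_iX_{iik}=0$ and $\sum_i\theta_iX_{kii}=0$ for each $k$.*

*Proof.* The eigenvalues are not ordered, so whatever we prove for the index $3$ holds for every index. Write $n=n_3$, $m=m_3$ and $d=(\lambda_1-\lambda_2)/(\lambda_1+\lambda_2)$. Then
$$nm=\frac1{\sigma\operatorname{tr}V}>\frac1{10},\qquad d^2=1-\frac{4nm}{(1-n)(1-m)}. \tag{5.2}$$
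Since $d^2\ge0$, we have $n+m\le1-3nm<\frac7{10}$. Together with $nm>\frac1{10}$, this forces
$$\tfrac15<n_i,\,m_i<\tfrac12,\qquad|\theta_i|<\tfrac3{10}. \tag{5.3}$$

The form $\mathcal Q$ splits into four blocks in disjoint sets of variables. The first involves $x_1=X_{123}$, $x_2=X_{231}$ and $x_3=X_{312}$, and equals
$$2\sum_{\text{cyclic}}\big(m_1(x_2^2+x_3^2)+\theta_1x_2x_3\big).$$
It is positive definite because $|\theta_i|<2m_i$.

The other three blocks correspond to $k=1,2,3$, and we treat $k=3$. Its variables are $a_i=X_{3ii}$ for $i=1,2,3$ and $b_i=X_{ii3}$ for $i=1,2$. They satisfy $a_3+b_1+b_2=0$ and $\sum\theta_ia_i=0$. The second constraint says that $\sum n_ia_i=\sum m_ia_i$, so the block equals
$$\mathcal Q_3=2\mathcal V+\theta_3a_3^2+\sum_{i=1}^2\big((2m_i+m+n)b_i^2+2\theta_ia_ib_i\big),\qquad\mathcal V=\sum_{i<j}m_im_j(a_i-a_j)^2 .$$
If $\theta=0$, this is positive definite on the subspace $a_3+b_1+b_2=0$.

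Otherwise, since $\sum\theta_i=0$, we can write
$$(a_1,a_2,a_3)=(a+\zeta\theta_2,\ a-\zeta\theta_1,\ a),\qquad b_1=-\tfrac a2+b,\qquad b_2=-\tfrac a2-b.$$
Substitute these, and use $n_1-n_2=(1-n)d$ and $m_1-m_2=-(1-m)d$. With $\kappa=(3-n-2m)d$, the result is
$$\mathcal Q_3=2\mathcal V+4\theta_1\theta_2\zeta b+\tfrac12(1+5n-4m)a^2+2\kappa ab+2(1+n)b^2 .$$
By (5.3),
$$\mathcal V\ge m\zeta^2(m_1\theta_2^2+m_2\theta_1^2)\ge\tfrac{100}9\,m(1-m)(\theta_1\theta_2\zeta)^2 .$$
Hence $2\mathcal V+4\theta_1\theta_2\zeta b\ge-\dfrac{9b^2}{50m(1-m)}$. Since $n>1/(10m)$,
$$2(1+n)-\frac9{50m(1-m)}>\frac{42}{25}+\frac{(1-2m)(1+8m)}{50m(1-m)}>\frac{42}{25}.$$
Therefore
$$\mathcal Q_3\ge\tfrac12(1+5n-4m)a^2+2\kappa ab+\tfrac{42}{25}b^2. \tag{5.4}$$

The right side is positive definite if $\kappa^2<\frac{21}{25}(1+5n-4m)$. By (5.2) and (5.3),
$$d^2<\frac{(1-2m)(5m-1)}{(10m-1)(1-m)}\le\frac38\cdot\frac{1-2m}{1-m},\qquad0<3-n-2m<2\left(\tfrac75-m\right),$$
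$$1+5n-4m>\frac{(1-2m)(1+4m)}{2m}.$$
So it suffices to check that $m(\frac75-m)^2\le\frac7{25}(1+4m)(1-m)$, that is,
$$25m^3-42m^2+28m\le7.$$
This cubic is increasing and equals $\frac{53}8$ at $m=\frac12$, so the inequality holds.

Thus $\mathcal Q_3>0$ unless $a=b=0$. In that case $\mathcal Q_3=2\mathcal V$, which is positive unless $\zeta=0$. ∎

From now on we assume the hypothesis of Theorem 2, and constants may depend on the solution.

**Proposition 9.** *The ratio $\lambda_{\max}/\lambda_{\min}$ is bounded on $M\times[0,T)$, and there is $\beta\in(0,1)$ such that*
$$|\mathring P|\le C\sigma^{1-\beta}. \tag{5.5}$$
*There is also a smooth function $U$ of $P$, homogeneous of degree $2\beta$, with $U\asymp\sigma^{2\beta}$ and $LU\le C\sigma^2U$.*

*Proof.* Choose $\Phi_0$ with $\max\Phi(\cdot,0)<\Phi_0<\log\frac{10}9$. The set of eigenvalue triples with $\Phi\le\Phi_0$ is compact modulo scaling. By Lemma 8 and compactness, there are $B,c>0$ such that $\mathcal Q+B|\nabla\Phi|_P^2\ge c|X|^2$ on this set.

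By (5.1), the function $\Psi=e^{B\Phi}-1$ satisfies
$$L\Psi=Be^{B\Phi}\big(L\Phi-B|\nabla\Phi|_P^2\big)\le-c\big(|X|^2+\sigma^2\Psi\big)$$
wherever $\Phi\le\Phi_0$. The maximum principle therefore keeps $\Phi<\Phi_0$. Since $\sigma\operatorname{tr}V-9=\sum_{i<j}(\lambda_i-\lambda_j)^2/(\lambda_i\lambda_j)$, we have $\Psi\asymp|\mathring P|^2/\sigma^2$.

We also have $|\nabla\Psi|_P+|\nabla\log K|_P\le C|X|$. By (2.4), $LK^\gamma\le C\gamma K^\gamma(|X|^2+\sigma^2)$ for $\gamma>0$. For small $\gamma$ it follows that
$$L(\Psi K^\gamma)\le-\tfrac c2K^\gamma|X|^2,\qquad L\big((1+\Psi)K^\gamma\big)\le C\sigma^2K^\gamma .$$
The first inequality bounds $\Psi K^\gamma$, which is (5.5) with $\beta=3\gamma/4$. The second gives the last claim, with $U=(1+\Psi)K^\gamma$. ∎

## 6. From pinching to bounds on the speed

By Lemma 5(i), $\lambda=\min_M\lambda_{\min}$ satisfies $\lambda'\ge2\lambda^3$. So $P\ge c>0$ and $T<\infty$. Define the scale
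$$s(t)=(\operatorname{avg}K)^{2/3}.$$
By (2.5) and the evolution of the volume,
$$\frac d{dt}\log s\ge\tfrac23\operatorname{avg}H>0. \tag{6.1}$$

We use three known results on closed three-manifolds with $\mathrm{Ric}\ge0$.

- *Almost-Schur lemma* [DT]: $\int(R-\operatorname{avg}R)^2\le24\int|\mathrm{Ric}-\frac13Rg|^2$.
- *Integral Myers theorem* [Au]: if $\operatorname{avg}\,(2-\mathrm{Ric}_{\min})_+^2$ is less than a universal constant, then $\operatorname{diam}\le4$.
- *Sobolev inequality* [SC]: if $\operatorname{diam}\le D$, then $(\operatorname{avg}f^6)^{1/3}\le C\operatorname{avg}(D^2|\nabla f|^2+f^2)$, with $C$ universal.

The next lemma is the intrinsic counterpart of [AM, Theorem 3.1].

**Lemma 10.** *For all $t<T$,*
$$\operatorname{avg}\sigma^2\le Cs^2,\qquad\operatorname{diam}g(t)\le Cs^{-1/2}.$$
*Moreover, $\operatorname{avg}|P/s-I|^2\to0$ along any sequence of times with $s\to\infty$.*

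*Proof.* Put $q=\operatorname{avg}\sigma^2$ and $\bar\lambda=\frac13\operatorname{avg}\sigma$. Note that $s^2\le Cq$. We have $\mathrm{Ric}=\sigma g-P$. The almost-Schur lemma, (5.5) and Jensen's inequality give
$$\operatorname{avg}|P-\bar\lambda I|^2\le3\operatorname{avg}|\mathring P|^2\le Cq^{1-\beta}.$$
If $q\to\infty$, it follows that $q/\bar\lambda^2\to9$ and $\operatorname{avg}|P/\bar\lambda-I|^2\to0$. Since $K$ is homogeneous of degree $\frac32<2$, also $s/\bar\lambda\to1$. This proves the last claim. With the integral Myers theorem applied to $sg$, it also proves both inequalities when $q$ is large.

When $q$ is bounded, we have $s(0)\le s\le C$. The inequalities then follow from $P\ge c$ and Myers' theorem. ∎

The following De Giorgi lemma needs ellipticity only on a band of levels. The truncation in its proof is standard for degenerate parabolic equations [Di].

**Lemma 11.** *Let $g(t)$, $-1\le t\le0$, be a positively curved solution with $P\le C_0$ and $\operatorname{diam}g(0)\le D$, where $D\ge1$. Put $d\mu_t=D^3\,dv_t/\mathrm{Vol}(g(0))$. Let $w\le2$ be smooth, with $Lw\le C_0$, and suppose that $P\ge C_0^{-1}$ where $0<w<1$. There is $\delta(C_0)>0$ such that*
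$$\int_{-1}^0\mu_t\{w>0\}\,dt\le\delta\quad\Longrightarrow\quad w(\cdot,0)\le1 .$$

*Proof.* The metrics $g(t)$ are uniformly equivalent, so
$$\Big(\int f^6\,d\mu_t\Big)^{1/3}\le C\int(|\nabla f|^2+f^2)\,d\mu_t.$$
For $k\ge0$, integration by parts gives
$$\frac d{dt}\int(w-k)_+^2\,d\mu_t+2\int_{\{w>k\}}|\nabla w|_P^2\,d\mu_t\le C\mu_t\{w>k\}.$$
Put $k_j=1-2^{-j}$, $t_j=-\frac12-2^{-j-1}$ and $A_j=\int_{t_j}^0\mu_t\{w>k_j\}\,dt$. The gradient of $f_j=\min\{(w-k_j)_+,2^{-j}\}$ vanishes almost everywhere outside $\{0<w<1\}$. Using a cutoff in time, we get
$$\sup_{t\ge t_{j+1}}\int f_j^2\,d\mu_t+\int_{t_{j+1}}^0\!\int|\nabla f_j|^2\,d\mu_t\,dt\le C2^jA_j .$$
Now $\int f^{10/3}\le(\int f^2)^{2/3}(\int f^6)^{1/3}$, and $f_j\ge2^{-j-1}$ on $\{w>k_{j+1}\}$. Hence $A_{j+1}\le C^{j+1}A_j^{5/3}$. If $A_0$ is small, then $A_j\to0$, so $w\le1$ for $t\ge-\frac12$. ∎

*Proof of Theorem 2.*

*Upper bound: $P\le Cs$.* Fix $t_0<T$. Let $U$ attain its maximum over $M\times[0,t_0]$ at $(x_1,t_1)$, and write this maximum as $\rho^{2\beta}$. It suffices to show that $\rho\le Cs(t_0)$.

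If $t_1<\rho^{-2}$, then either $t_1\le T/2$ or $\rho^2<2/T$. In both cases $\rho\le C\le C's(t_0)$.

Otherwise rescale so that $\rho=1$, and shift $t_1$ to $0$. Let $s_1\le C$ be the rescaled value of $s(t_1)$. On $[-1,0]$ we have $P\le C$, and $P\ge c$ where $U>\frac12$. So Lemma 11 applies to $w=4U-2$, with $D=Cs_1^{-1/2}$. By Lemma 10, the monotonicity of $s$ and Chebyshev's inequality,
$$\mu_t\{w>0\}\le CD^3s_1^2\le Cs_1^{1/2}.$$
But $w(x_1,0)=2$. Hence $s_1\ge c$, which means that $\rho\le Cs(t_1)\le Cs(t_0)$.

By Theorem 1(b), we now know that $s\to\infty$ as $t\to T$. By Lemma 10 the diameter tends to zero.

*Lower bound: $P\ge cs$.* Take $t_1$ near $T$. Rescale so that $s(t_1)=1$, and shift $t_1$ to $0$. On $[-1,0]$ we have $P\le C$ and $LU\le CU$. Thus
$$\max U(\cdot,t)\ge c\max U(\cdot,0)\ge c'.$$
By the upper bound,
$$c_0\le s(t)\le1\qquad(-1\le t\le0), \tag{6.2}$$
with $c_0>0$ independent of $t_1$.

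Put $w=2-4c_0^{-3/2}K$. Then $Lw\le0$ by (2.5), and $P\ge c$ where $w<1$ by Proposition 9. By the last claim of Lemma 10, the volume fraction of $\{w>0\}=\{K<\frac12c_0^{3/2}\}$ tends to zero as $t_1\to T$, uniformly on $[-1,0]$. Lemma 11, with $D=C$, gives $K(\cdot,0)\ge\frac14c_0^{3/2}$. By Proposition 9, this is the lower bound.

*Convergence.* We now have $P\asymp s$. By (6.2) and Theorem 1(a), all derivatives of the curvature of $s(t)g(t)$ are bounded. By (5.5), this metric has $|\mathring P|\le\delta(t):=Cs^{-\beta}$. By (6.1), $s'\ge cs^3$, so
$$\int^Ts^2\sqrt\delta\,dt\le C\int^\infty s^{-1-\beta/2}\,ds<\infty .$$
Lemma 7 shows that the flow converges.

Finally, $\sigma\operatorname{tr}V$ is convex in the middle eigenvalue. It is therefore at most $5+2(r+r^{-1})$, where $r=\lambda_{\max}/\lambda_{\min}$. This is less than $10$ when $r<2$. ∎

## 7. Negative curvature

Now let $\varepsilon=-1$. The reaction term in (2.1) no longer improves pointwise pinching, so we use integral quantities. We need two facts from [CH, §5]:
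$$\frac d{dt}\int\sigma\,dv=3\int\det P\,dv,\qquad J(g):=\int\Big(\frac\sigma3-(\det P)^{1/3}\Big)dv\quad\text{is nonincreasing.}$$

We also use an elementary estimate. If a tensor $E$ satisfies $|E|+|\nabla E|\le C$ on a manifold with $|P|\le C$, then
$$\max|E|^5\le\frac{C'}{v(g)}\int|E|^2\,dv. \tag{7.1}$$
Indeed, $|E|\ge\frac12\max|E|$ on a ball of radius $c\max|E|$. By the Bishop–Gromov inequality, this ball has volume at least $c\,v(g)\max|E|^3$.

*Proof of Theorem 3(a).* Convergence clearly implies that $\Theta$ is bounded. Conversely, suppose that $\Theta\le\Theta_1$, and put $s(t)=\min_M\lambda_{\min}$. The metrics $sg$ have curvature in $[-\Theta_1,-1]$.

Belegradek [Be] proved that closed manifolds of a fixed dimension at least three, with fixed fundamental group and curvature in $[-\Theta_1,-1]$, form a precompact class in the Lipschitz topology. Hence the metrics $sg$ have bounded diameter, volume comparable to $1$, and $v(sg)\ge c$.

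It follows that $P\asymp s\asymp\mathrm{Vol}(g)^{-2/3}$. The volume increases, so $P$ is bounded, and $T=\infty$ by Theorem 1(b). Next,
$$\frac d{dt}\mathrm{Vol}(g)^{4/3}=\tfrac43\mathrm{Vol}(g)^{4/3}\operatorname{avg}H\asymp1,$$
so $s\asymp(1+t)^{-1/2}$. Theorem 1(a), applied after rescaling on $[t/2,t]$, bounds all derivatives of the curvature of $sg$ for $t\ge1$.

Finally, $J(sg)=s^{1/2}J(g)\le Cs^{1/2}$, and for the metric $sg$ the integrand of $J$ is comparable to $|\mathring P|^2$. By (7.1), this metric has $|\mathring P|\le\delta(t):=Cs^{1/10}$. Since $\int^\infty s^{2+1/20}\,dt<\infty$, Lemma 7 applies. ∎

Integral hypotheses like the one in (b) were used for the Ricci flow by Ye [Ye], and for Einstein metrics by Tian and by Hamenstädt and Jäckel (see [HJ]).

*Proof of Theorem 3(b).* Constants depend only on $\Theta_0$, and we take $\delta_0\le\frac14$. Since $v(g_0)\le\mathrm{Vol}(g_0)$, some point has $|P-I|\le\frac12$. Hence $\frac16\le P\le\frac92$ at $t=0$.

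By Lemma 5(ii), $\max\lambda_{\max}$ does not increase while $\Theta\le3$. By (2.6) and Theorem 1(b), there is $t_1=t_1(\Theta_0)>0$ such that the flow exists on $[0,t_1]$, with $\Theta\le3$ and $\frac1{18}\le P\le\frac92$.

Pass to $\tilde g=(1+4t)^{-1/2}g$ and $\tau=\frac14\log(1+4t)$. Then
$$\partial_\tau\tilde g=2h-2\tilde g.$$
Here and below all quantities refer to $\tilde g$. Put $E=P-I$ and
$$\mathcal I=\int(\sigma-3-\log\det P)\,dv.$$
The integrand is $\frac12|E|^2+O(|E|^3)$, and it is comparable to $|E|^2$ on compact sets of positive matrices. In the normalized flow,
$$\partial_\tau dv=(H-3)\,dv,\qquad L\log\det P\ge6-2H,\qquad\frac d{d\tau}\int\sigma\,dv=\int(3\det P-\sigma)\,dv.$$
Therefore
$$\frac{d\mathcal I}{d\tau}\le\int\big(3\det P-\sigma-(1+\log\det P)(H-3)\big)\,dv=\int\big(-|E|^2-(\operatorname{tr}E)^2+O(|E|^3)\big)\,dv. \tag{7.2}$$
In particular, there is a universal $\eta_0\in(0,\frac12)$ such that $\mathcal I'\le-\mathcal I$ whenever $\max|E|\le\eta_0$.

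Let $\tau_1$ correspond to $t_1$. On $[0,\tau_1]$, (7.2) gives $\mathcal I'\le C\mathcal I$, and the metrics are uniformly equivalent. So $\mathcal I(\tau_1)\le C\delta_0v(g_0)$. By Theorem 1(a) and (7.1), $|E|\le C\delta_0^{1/5}$ at time $\tau_1$.

For small $\delta_0$, let $[\tau_1,\tau_2)$ be the maximal interval on which the flow exists and
$$|E|<\eta_0,\qquad\tfrac12\tilde g(\tau_1)<\tilde g(\tau)<2\tilde g(\tau_1).$$
On this interval $v(\tilde g)\ge c\,v(g_0)$ by Bishop–Gromov, $|\nabla P|\le C$ by Theorem 1(a), and $\mathcal I\le C\delta_0e^{-\tau}v(g_0)$. Hence (7.1) gives
$$|E|+|\partial_\tau\tilde g|\le C(\delta_0e^{-\tau})^{1/5}.$$
If $\delta_0$ is small, this keeps both defining inequalities strict by a fixed margin. By Theorem 1(b), $\tau_2=\infty$. Thus $\Theta$ is bounded, and part (a) gives convergence. ∎

*Proof of Corollary 4.* Fix an embedded horospherical torus $\mathbb T\subset N$. Constants may depend on $N$ and $\mathbb T$. Given a slope of large length $\ell$ on $\mathbb T$, define $r_0$ by $\ell=\pi e^{r_0}$. Write the metric of $\mathbb T$ as $\frac14e^{2r_0}(d\phi^2+dz^2)$, with the slope given by the lattice vector $(2\pi,0)$.

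Fix a smooth function $\chi$ with values in $[0,1]$ that equals $1$ on $(-\infty,-1]$ and vanishes near $0$. Replace the cusp by the solid torus $0\le r\le r_0$ with metric
$$dr^2+f_-^2\,d\phi^2+f_+^2\,dz^2,\qquad f_\pm=\tfrac12\big(e^r\pm\chi(r-r_0)e^{-r}\big). \tag{7.3}$$
This is a hyperbolic tube for $r\le r_0-1$, and it agrees with the cusp metric near $r=r_0$.

The eigenvalues of $P$ are $f_\pm''/f_\pm$ and $f_+'f_-'/(f_+f_-)$. They are $1+O(\ell^{-2})$, and they equal $1$ outside the layer $r_0-1\le r\le r_0$, which has bounded volume. So $\Theta=1+O(\ell^{-2})$ and $\int|P-I|^2\,dv=O(\ell^{-4})$.

Every unit ball centred in the solid torus contains a product of an interval of length $\frac14$ in $[\frac14,r_0]$ with a disc of fixed radius in $\mathbb T$. Such a product has volume at least $c\ell^{-2}$. Unit balls centred elsewhere have volume at least $c$. Hence $v\ge c\ell^{-2}$, and Theorem 3(b) applies for large $\ell$. Only finitely many slopes have length below a given bound. ∎
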